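\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\La}{\Lambda}
\newcommand{\HH}{{\cal H}}
\newcommand{\TT}{{\cal T}}
\newcommand{\OO}{{\cal O}}
\newcommand{\PP}{{\cal P}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{{\,\textup d}}
\newcommand{\ii}{{\textup i}}
\newcommand{\Ran}{\mathop{\rm Ran}\nolimits}
\newcommand{\rank}{\mathop{\rm rank}\nolimits}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\go}{\rightsquigarrow}

\theoremstyle{plain}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{mcorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
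\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{A Kalman criterion for the controllability of polynomial parabolic systems by finitely many Fourier modes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study parabolic systems on a torus of any dimension whose nonlinear term is an arbitrary polynomial in the solution and its gradient. Nothing is assumed about its degree, parity or sign, and solutions may blow up. We give a necessary and sufficient condition, of Kalman type, for such a system to be steered exactly to zero, from any state and in any time, by a force acting on finitely many Fourier modes. The same condition implies global approximate controllability. For reaction--diffusion systems, for systems in one space dimension, and for systems with algebraic coefficients, both properties are equivalent to a rank condition.
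\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}\label{S:0}

Let $d,n\ge1$. We are concerned with the system
\begin{equation}\label{0.1}
\p_tu=Lu+F(u)+\eta(t,x),\qquad u(0)=u_0,\qquad x\in\T^d,\quad u(t,x)\in\R^n.
\end{equation}
Here $L$ is a matrix differential operator of order $m\ge2$ with constant real coefficients. Its symbol, defined by $L(ze_k)=(L_kz)e_k$ with $e_k=e^{\ii\lag k,x\rag}$, is assumed to satisfy
\begin{equation}\label{0.2}
{\rm Re}\,\lag L_kz,z\rag\le (C_L-\nu|k|^m)|z|^2,\qquad k\in\Z^d,\ z\in\C^n,
\end{equation}
for some $\nu,C_L>0$. The nonlinear term is $F(u)=f(u,\nabla u)$, where $f$ is \emph{any} real polynomial map without terms of degree $0$ or $1$. Thus
$$
F(u)=\sum_{j=2}^pF_j(u,\ldots,u),
$$
with $F_j$ symmetric and $j$-linear. We work in $H^s=H^s(\T^d,\R^n)$ with a fixed $s>d/2+2$. The Cauchy problem is then locally well posed, but in general not globally.

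The control $\eta$ takes values in the space $\HH_N$ of real trigonometric polynomials with frequencies $|k|\le N$. Let $J_T=[0,T]$. System~\eqref{0.1} is \emph{null controllable} in time $T$ by $\HH_N$-valued control if, for any $u_0\in H^s$, there is $\eta\in L^2(J_T,\HH_N)$ such that the solution exists on $J_T$ and $u(T)=0$. It is \emph{approximately controllable} in time $T$ if, for any $u_0\in H^s$, the states $u(T)$ obtained with such controls are dense in $H^s$. Our aim is to decide, in terms of $L$ and $F$, whether these properties hold for some $N$.

To state the answer, take vectors $z_1,\ldots,z_j$ of the standard basis and frequencies with $k_1+\ldots+k_j=k$. Then $F_j(z_1e_{k_1},\ldots,z_je_{k_j})=g\,e_k$, where $g\in\C^n$ is a polynomial in the frequencies. Eliminate $k_1$ and expand $g$ in monomials of the components of $\ii k_2,\ldots,\ii k_j$. The coefficients are vectors depending polynomially on $k$. Let $B_j(k)$ be the matrix having all these vectors as columns, let $B=[B_2,\ldots,B_p]$, and set
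$$
K(k)=\big[B(k),\,L_kB(k),\ldots,L_k^{n-1}B(k)\big],\qquad \sigma(k)=\min_{|z|=1}|K(k)^*z|.
$$
So $K(k)$ is the Kalman matrix of the linear system for the $k$-th mode, in which the nonlinear term is treated as an input.

\begin{mtheorem}
System~\eqref{0.1} is null controllable in every time $T>0$ by $\HH_N$-valued control, for some $N$, if and only if
\begin{equation}\label{0.3}
\lim_{|k|\to\infty}|k|^{-m}\log\sigma(k)=0.
\end{equation}
If \eqref{0.3} holds, then $N$ can be chosen so that the system is also approximately controllable in every time $T>0$.
\end{mtheorem}

Here $\log0=-\infty$. Since $\sigma(k)$ grows at most polynomially, \eqref{0.3} is only a lower bound. In the following cases it reduces to a rank condition.

\begin{mcorollary}
Assume that one of the following holds: a) $f$ does not depend on $\nabla u$, and $L$ is a matrix polynomial in $\Delta$; b) $d=1$; c) the coefficients of $L$ and $f$ are algebraic numbers. Then these assertions are equivalent:
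\begin{enumerate}
\item[(i)] $\rank K(k)=n$ for all but finitely many $k\in\Z^d$;
\item[(ii)] system~\eqref{0.1} is approximately controllable for some $T$ and $N$;
\item[(iii)] system~\eqref{0.1} is null controllable for some $T$ and $N$;
\item[(iv)] for some $N$, it has both properties for every $T>0$.
\end{enumerate}
\end{mcorollary}

Consider, for instance, a reaction--diffusion system
$$
\p_tu=D\Delta u+Au+f(u)+\eta .
$$
The columns of $B$ are then the coefficients of the monomials of $f$, up to nonzero factors. Condition (i) says that the pair $(A-\lambda D,B)$ satisfies Kalman's condition for some $\lambda\in\R$. When $D=\nu I$, the only obstruction to controllability is therefore a nonzero family of linear combinations of the components that solves a closed linear system. Small divisors can matter for other systems. For $\p_tu=\Delta u+\lag\omega,\nabla(u^2)\rag+\eta$ we have $\sigma(k)=|\lag\omega,k\rag|$, so null controllability in every time depends on the arithmetic of $\omega\in\R^d$.

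Control by finitely many Fourier modes goes back to Agrachev and Sarychev \cite{AS05,AS06}, who treated the 2D Navier--Stokes and Euler systems. Shirikyan \cite{Shi06,Shi07} obtained approximate controllability and exact controllability in projections for the 3D Navier--Stokes system. Glatt-Holtz, Herzog, and Mattingly \cite{GHM18} gave an abstract form of the method, building on the work of Jurdjevic and Kupka \cite{JK85} on polynomial ODEs. Our starting point is the paper \cite{Ner21} of Nersesyan, which proves approximate controllability of the scalar heat equation with a polynomial nonlinearity in any dimension. Buffe, Duca, and Parada \cite{BDP26} extended it to compact manifolds and characterised the families of profiles whose powers generate a dense space. A recent result for a coupled system is given in \cite{HMW26}. For multiplicative controls, Duca, Pozzoli, and Urbani \cite{DPU24} combined saturation with exact controllability to a constant state on the circle.

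In these works a saturation property is assumed, or is checked for a particular equation. The Main Theorem replaces it with a necessary and sufficient condition that applies to all systems of the form~\eqref{0.1}, and it gives exact controllability to zero as well. Criteria of this kind are known for \emph{linear} parabolic systems with localised controls \cite{ABDG09}, and so is the role of small divisors \cite{ABGT14}. Saturation by the terms of highest degree does not suffice here. For example, the Corollary applies to
\begin{equation}\label{0.4}
L=\Delta,\qquad f(a,b,c)=(b^2,\;a^2,\;a^4b+ab^4).
\end{equation}
The quintic terms point in the direction of $c$ and do not depend on $c$, so that saturation stops after one step. The modes of $a$ and $b$ have to come from the quadratic terms. But a large control that brings these into play also produces, in general, a much larger error in $c$.

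The proof has a local and a global part. In the local part, we use Coron's return method \cite{Cor92}; see \cite{CGR10} for its use with parabolic systems. Any path of trigonometric polynomials of low degree is an exact controlled trajectory. We construct a small loop of this kind along which the linearised system controls all frequencies $|k|\le\La$ at cost $\La^{C\La}$. The loop is assembled from polynomially many pieces by a determinant-doubling argument, like the one used for barycentric spanners in \cite{AK08}. Dissipation beats this cost, and an iteration of Lebeau--Robbiano type \cite{LR95} gives local null controllability.

In the global part, we allow additional controls in the range of a constant-coefficient differential operator, and we remove them by Noetherian induction. At each stage, we follow the leading terms produced by large controls, and one of two things happens. The directions obtained may close up into a cycle, which then generates all its own frequencies. Or they may end in directions that do not act on the rest of the system, like $c$ in~\eqref{0.4}. In the second case, we create a very small signal by the local theory and amplify it with large low modes. Thus the exact local result is needed even for our proof of approximate controllability.

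Let us state the limits of the result. The control acts on all components, and we do not estimate the smallest possible $N$. Nonlocal terms, such as the pressure, and the non-polynomial perturbations allowed in \cite{Ner21} are not covered. We do not know whether (i) implies approximate controllability when \eqref{0.3} fails.

Section~\ref{S:1} collects standard facts on the Cauchy problem. In Section~\ref{S:2}, we derive the Main Theorem and the Corollary from a local and a global proposition. These are proved in Sections~\ref{S:3} and~\ref{S:4}.

\subsection*{Notation}

\noindent $\T^d=\R^d/2\pi\Z^d$ carries the normalised measure, $\hat u(k)$ are the Fourier coefficients of $u$, and $\lag k\rag=1+|k|$.

\smallskip\noindent $\|\cdot\|_s$ and $\|\cdot\|$ are the norms of $H^s$ and $L^2$, and $\lag\cdot,\cdot\rag$ is the Hermitian product of $\C^n$ or $L^2$. Real operators are extended to complex functions by (multi)linearity.

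\smallskip\noindent $\TT=\bigcup_N\HH_N$, and $\Pi_N$ is the orthogonal projection onto $\HH_N$.

\smallskip\noindent $|u|_\rho=\sum_k\lag k\rag e^{\rho\lag k\rag}|\hat u(k)|$. A function is analytic if $|u|_\rho<\infty$ for some $\rho>0$.

\smallskip\noindent In an argument of a multilinear map, $v^j$ means $v$ repeated $j$ times.

\smallskip\noindent $C$ and $c$ are positive constants that may change from line to line.

\section{Local well-posedness and stability}\label{S:1}

For a bounded measurable $y:J_T\to H^s$, consider the equation
\begin{equation}\label{1.1}
u(t)=y(t)+\int_0^te^{(t-\tau)L}F(u(\tau))\dd\tau .
\end{equation}
Problem~\eqref{0.1} corresponds to $y(t)=e^{tL}u_0+\int_0^te^{(t-\tau)L}\eta\dd\tau$. By \eqref{0.2}, this function depends continuously, in $C(J_T,H^s)$, on $(u_0,\eta)\in H^s\times L^2(J_T,H^{s-1})$. Discontinuous $y$ will describe impulsive controls.

\begin{proposition}\label{P:1.1}
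\begin{enumerate}
\item[(i)] Eq.~\eqref{1.1} has at most one bounded solution. A solution exists if $T$ is small in terms of $\sup\|y\|_s$, and then $\sup\|u-y\|_s\le C\sqrt T$, where $C$ depends only on a bound for $\sup\|y\|_s$.
\item[(ii)] If a solution exists on $J_T$ for some $y$, then it exists for all nearby $y$ and depends on them in a Lipschitz way, in the supremum norm.
\item[(iii)] If $\eta=0$, the solution of \eqref{0.1} is analytic for all small $t>0$.
\end{enumerate}
Assertions (i) and (ii) also hold with $|\cdot|_\rho$ in place of $\|\cdot\|_s$.
\end{proposition}

\begin{proof}
The map $F:H^s\to H^{s-1}$ is Lipschitz on bounded sets, and the norm of $e^{tL}:H^{s-1}\to H^s$ is at most $Ct^{-1/2}$. The contraction principle and the singular Gronwall inequality give (i) and (ii). The weights $e^{\rho\lag k\rag}$ are submultiplicative, so the same proof works for $|\cdot|_\rho$. It also works with the weight $e^{t|k|}$, because $|k|\le\nu|k|^m/2+C$. This gives (iii), as in \cite{FT89}.
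\end{proof}

We set
$$
A(\zeta)=DF(\zeta)=\sum_jjF_j(\,\cdot\,,\zeta^{j-1}).
$$
Let $\zeta(t)\in\HH_R$ satisfy $\|\zeta(t)\|\le1$. The same estimates show that the propagator $U(t,\tau)$ of $\dot w=Lw+A(\zeta(t))w$ is bounded in $L^2$ and in $H^s$ on bounded time intervals, uniformly with respect to $\zeta$.

\section{Main result}\label{S:2}

We begin with two algebraic lemmas. Set $\sigma_k(z)=|K(k)^*z|$.

\begin{lemma}\label{L:2.1}
There is $\kappa>0$ such that, for $k\in\Z^d$, $z\in\C^n$, and $t$ in a bounded interval,
\begin{gather}
\sigma_k(L_k^*z)\le C\lag k\rag^\kappa\sigma_k(z),\qquad
\sigma_k(e^{tL_k^*}z)\le C\lag k\rag^\kappa e^{-\nu|k|^mt}\sigma_k(z),\label{2.1}\\
|\lag F_j(v_1,\ldots,v_j),ze_k\rag|\le C\sigma_k(z)\|v_1\|_s\cdots\|v_j\|_s.\label{2.2}
\end{gather}
\end{lemma}

\begin{proof}
The first inequality follows from the Cayley--Hamilton theorem. For the second, write $e^{tL_k^*}$ as a polynomial in $L_k^*$ by Newton's interpolation formula at the eigenvalues. By \eqref{0.2}, the divided differences of $\lambda\mapsto e^{t\lambda}$ are $O(e^{-\nu|k|^mt})$. It remains to apply the first inequality at most $n-1$ times and to enlarge $\kappa$. Finally, in the expansion defining $B_j(k)$, each of $k_2,\ldots,k_j$ appears with degree at most two. Since $\sum_l\lag l\rag^2|\hat v(l)|\le C\|v\|_s$, we get \eqref{2.2}.
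\end{proof}

Let $G$ be any $j$-linear differential operator with constant real coefficients and values in $\R^n$, where $j\ge2$. Its arguments may be scalar or vector functions. We define its symbol by
$$
G(z_1e_{k_1},\ldots,z_je_{k_j})=g(k_1,\ldots,k_j;z_1,\ldots,z_j)e_k,\qquad k=k_1+\ldots+k_j,
$$
and the matrix $B_G(k)$ exactly as we defined $B_j(k)$. The range of $B_G(k)$ is the span of all values of the symbol with total frequency $k$. In particular, it does not depend on the order of the arguments. The next lemma says that this range is already produced by one smaller frequency interacting with bounded ones.

\begin{lemma}\label{L:2.2}
Let $q$ be a nonzero polynomial on $\R^d$. There are $R$ and $C$ such that, for $|k|>R$ and $z\in\C^n$,
$$
|B_G(k)^*z|\le C\max\,|q(k_1)|\,|\lag g(k_1,\ldots,k_j;z_1,\ldots,z_j),z\rag|,
$$
where the maximum is over basis vectors $z_i$ and frequencies with
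$$
k_1+\ldots+k_j=k,\qquad |k_1|\le|k|-1,\qquad|k_2|,\ldots,|k_j|\le R.
$$
Consequently, those values of the symbol for which, in addition, $q(k_1)\ne0$ span the range of $B_G(k)$.
\end{lemma}

\begin{proof}
Fix $k$, $z$, and the $z_i$, and regard $q(k_1)$ and $\lag g,z\rag$ as polynomials in $(k_2,\ldots,k_j)$. The top homogeneous part of the first is nonzero and independent of $k$, so its norm is at least $c$. Up to conjugation and powers of $\ii$, the coefficients of the second are the components of $B_G(k)^*z$ that correspond to $z_1,\ldots,z_j$. For polynomials of bounded degree, the norm of a product is at least a constant times the product of the norms, by compactness.

Let $D$ bound the degree of the product. Its norm is equivalent to its maximum over the grid $(l,0,\ldots,0)+\{0,\ldots,D\}^{d(j-1)}$, for any fixed $l\in\Z^d$. We take $l$ among the $2d$ vectors of length $R'$ on the coordinate axes. If $|k|\ge R'\sqrt d$, one of them satisfies $|k-l|\le|k|-R'/(2\sqrt d)$. If the integer $R'$ is large enough in terms of $d,j,D$, then $|k_1|\le|k|-1$ on the whole grid.
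\end{proof}

The sufficiency of \eqref{0.3} rests on the following two results, proved in Sections~\ref{S:3} and~\ref{S:4}.

\begin{proposition}\label{P:2.3}
Under condition \eqref{0.3}, there is $N_0$ such that the following hold with bounded $\HH_{N_0}$-valued controls.
\begin{enumerate}
\item[(i)] For any $T>0$, all states in some neighbourhood of zero in $H^s$ can be steered to zero in time $T$.
\item[(ii)] For any $w\in\TT$, there are positive numbers $\e_j\to0$ and states $v_j$, reachable from zero in times tending to zero, such that $\e_j^{-1}v_j\to w$ in $H^{s+1}$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P:2.4}
Under condition \eqref{0.3}, there is $N$ such that, for any $u_0,u_1\in H^s$ and $\e>0$, some $\HH_N$-valued control steers $u_0$ to the $\e$-neighbourhood of $u_1$ in a time less than $\e$.
\end{proposition}

\begin{proof}[Proof of the Main Theorem]
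{\it Step~1.~Sufficiency.} We may assume that $N\ge N_0$. By Proposition~\ref{P:2.4}, we can steer $u_0$ as close to zero as we wish in a time less than $T/3$. By Proposition~\ref{P:2.3}\,(i), we then reach zero in a further time $T/3$. The zero control keeps the state there, which proves null controllability. To approach a target $u_1$, we wait at zero and then use a control from Proposition~\ref{P:2.4}, timed so as to end at $T$.

\smallskip
{\it Step~2.~Necessity.} Let $u$ be a solution on $J_T$ with $\HH_N$-valued control. By Duhamel's formula and Lemma~\ref{L:2.1},
\begin{equation}\label{2.3}
\big|\lag\hat u(T,k),z\rag-\lag\hat u_0(k),e^{TL_k^*}z\rag\big|\le C(u,T)\lag k\rag^\kappa\sigma_k(z),\qquad|k|>N.
\end{equation}
Suppose that \eqref{0.3} fails. Then there are $c>0$, frequencies $k_j$ with $|k_j|$ strictly increasing, and unit vectors $z_j$ such that $\sigma_{k_j}(z_j)\le e^{-c|k_j|^m}$. Let $\|L_k\|\le C_1|k|^m$ for $k\ne0$, and take $T<c/C_1$. Choose a real $u_0\in H^s$ such that $\hat u_0(k_j)$ has length $e^{-|k_j|}$ and the direction of $e^{TL_{k_j}^*}z_j$. If $u(T)=0$, then \eqref{2.3} gives
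$$
e^{-|k_j|-C_1T|k_j|^m}\le C(u,T)\lag k_j\rag^\kappa e^{-c|k_j|^m}
$$
for all large $j$, which is impossible.
\end{proof}

\begin{proof}[Proof of the Corollary]
Suppose that $\sigma_k(z)=0$ for some $|k|>N$ and $z\ne0$. By \eqref{2.3}, the number $\lag\hat u(T,k),z\rag$ does not depend on the control, and it is nonzero for a suitable $u_0$. Hence each of (ii) and (iii) implies (i).

It remains to deduce \eqref{0.3} from (i). The polynomial $q(k)=\det K(k)K(k)^*$ satisfies
\begin{equation}\label{2.4}
\sigma(k)\ge c\lag k\rag^{-C}|q(k)|,
\end{equation}
and by (i) it vanishes at only finitely many points of $\Z^d$. In cases a) and b), it is a polynomial of one variable, $|k|^2$ or $k$, so $|q(k)|\ge c$ for large $k$. In case c), a fixed integer multiple of $q(k)$ is an algebraic integer in a fixed number field, and its conjugates are $O(\lag k\rag^C)$. Their product is a rational integer. Hence $|q(k)|\ge c\lag k\rag^{-C}$ whenever $q(k)\ne0$.
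\end{proof}

\section{Proof of Proposition~\ref{P:2.3}}\label{S:3}

Let $q=\det KK^*$. Fix an integer $R$ such that $\sigma(k)>0$ for $|k|>R$, and such that Lemma~\ref{L:2.2} holds for $q$ and for each $F_j$. We take $N_0=pR$ and write $\HH=\HH_{N_0}$. The reason for this choice is that every Lipschitz path $\zeta(t)\in\HH_R$ solves the system with the $\HH$-valued control
\begin{equation}\label{3.1}
\dot\zeta-L\zeta-F(\zeta).
\end{equation}

In this section, we redefine $\sigma_k(z)=|z|$ for $|k|\le N_0$. Lemma~\ref{L:2.1} remains valid, each $\sigma_k$ is a norm, and by \eqref{2.4}
\begin{equation}\label{3.2}
c\lag k\rag^{-C}|q(k)||z|\le\sigma_k(z)\le C\lag k\rag^C|z|.
\end{equation}
We denote by $\sigma_k^*$ the dual norm on $\C^n$ and set
$$
[u]=\sup_k\lag k\rag^{-\kappa}\sigma_k^*(\hat u(k)),\qquad\tn u=\|u\|_s+[u].
$$
By the definition of $B_j$, for $\zeta\in\HH_R$ with $\|\zeta\|\le h\le1$ we have
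\begin{equation}\label{3.3}
\|A(\zeta)^*(ze_k)\|\le C\sum_{j=2}^ph^{j-1}|B_j(k)^*z|\le C\sigma_k(z).
\end{equation}

Below, $\La$ is a large integer, and no constant depends on it. We first study the linearised system
\begin{equation}\label{3.4}
\dot w=Lw+A(\zeta(t))w+\eta .
\end{equation}
A \emph{loop} of duration $t\le1$ is a Lipschitz path $\zeta:J_t\to\HH_R$ with $\zeta(0)=\zeta(t)=0$ and $\|\dot\zeta\|\le1$.

\begin{proposition}\label{P:3.1}
For large $\La$, there is a loop $\zeta$ of duration $\theta\le1/\La$ with the following property. For any $y\in\HH_\La$, there is an $\HH$-valued control with $\sup\|\eta\|\le\La^{C\La}[y]$ such that the solution of \eqref{3.4} with $w(0)=0$ satisfies $\Pi_\La w(\theta)=y$.
\end{proposition}

\begin{proof}
A \emph{program} is a loop $\zeta$ together with an $\HH$-valued control satisfying $\|\eta\|\le1$. Its \emph{output} is the final value of the solution of \eqref{3.4} issued from zero. Programs can be concatenated, and they can be translated in $x$. For $\varphi\in L^2$, set
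$$
\sn\varphi^2=\sum_{|k|\le\La}\sigma_k(\hat\varphi(k))^2 .
$$

{\it Step~1.~Short programs.} Let $\varphi\in\HH_\La$, and consider a program of duration $t$ with output $b$. For $0\le\tau\le t$,
$$
U(t,\tau)^*\varphi=e^{(t-\tau)L^*}\varphi+\int_\tau^tU(\tau',\tau)^*A(\zeta(\tau'))^*e^{(t-\tau')L^*}\varphi\dd\tau'.
$$
By \eqref{2.1}, \eqref{3.2}, and \eqref{3.3}, there is $C_0\ge m$ such that $\sn{U(t,\tau)^*\varphi-\varphi}\le t\La^{C_0}\sn\varphi$. Moreover, $\lag b,\varphi\rag=\int_0^t\lag\eta,U(t,\tau)^*\varphi\rag\dd\tau$. Therefore
\begin{equation}\label{3.5}
\sn{U(t,0)^*\varphi}\ge\tfrac12\sn\varphi,\qquad|\lag b,\varphi\rag|\le2\sn\varphi\qquad\text{if }t\La^{C_0}\le\tfrac12 .
\end{equation}
We put $\delta=\La^{-C_0-d-4}$ and $h=\delta\La^{-1-\deg q}$.

\smallskip
{\it Step~2.~Lowering the frequency.} Let $N_0<|k|\le\La$ and $z\in\C^n$. We claim that there are a loop of duration at most $2\delta$, with total propagator $U$, and a frequency $|k'|\le|k|-1$, such that the $k'$-th Fourier coefficient $z'$ of $U^*(ze_k)$ satisfies
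\begin{equation}\label{3.6}
\sigma_{k'}(z')\ge\La^{-C}\sigma_k(z).
\end{equation}

Let $z(t)=e^{tL_k^*}z$ and $\beta(z)=\sum_jh^{j-1}|B_j(k)^*z|$. Each component $g$ of $B(k)^*z(t)$ solves a linear ODE of order $n$ with constant coefficients, whose characteristic roots have modulus at most $1/\delta$. Rescaling time and using the compactness of this set of equations, we get
$$
\sum_{i<n}\delta^i|g^{(i)}(0)|+\delta\max_{[0,2\delta]}|\dot g|\le C\max_{[0,\delta]}|g|.
$$
Let $t_*\in[0,\delta]$ maximise $\beta(z(t))$, and set $z_*=z(t_*)$ and $\beta_*=\beta(z_*)$. The numbers $g^{(i)}(0)$, $i<n$, are the components of $K(k)^*z$. Hence
\begin{equation}\label{3.7}
\beta_*\ge ch^{p-1}\delta^{n-1}\sigma_k(z),\qquad\beta(z(t)-z_*)\le C\frac h\delta\beta_*\quad\text{for }t\in[t_*,t_*+h].
\end{equation}

Let $\chi(t)=\min(t,1-t)$. For $\xi\in\HH_R$, define
$$
\bar A(\xi)=\int_0^1A(h\chi(t)\xi)\dd t=\sum_jc_jh^{j-1}F_j(\,\cdot\,,\xi^{j-1}),
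$$
where the $c_j$ are positive constants. For a polynomial of degree less than $p$ on the fixed space $\HH_R$, the supremum on the unit ball dominates, up to a constant, all coefficients of the polarised homogeneous parts. By Lemma~\ref{L:2.2}, we can therefore find $\xi$ with $\|\xi\|\le1$, a frequency $|k'|\le|k|-1$, and a basis vector $z_1$ such that $\psi=z_1e_{k'}$ satisfies
\begin{equation}\label{3.8}
|q(k')|\,|\lag\bar A(\xi)\psi,z_*e_k\rag|\ge c\beta_*.
\end{equation}
Take $\zeta(t)=h\chi(t/h)\xi$ on $[0,h]$ and $\zeta=0$ on $[h,h+t_*]$. Since $k'\ne k$, Duhamel's formula gives
$$
\lag z_1,z'\rag=\int_0^h\big\lag U(t,0)\psi,\,A(\zeta(t))^*\big(z(t_*+h-t)e_k\big)\big\rag\dd t .
$$
We have $\|U(t,0)\psi-\psi\|\le Ct\La^m\le Ch/\delta$. Together with \eqref{3.3} and \eqref{3.7}, this yields
$$
\lag z_1,z'\rag=h\lag\bar A(\xi)\psi,z_*e_k\rag+O(h^2\beta_*/\delta).
$$
As $|q(k')|h/\delta\le C/\La$, inequality \eqref{3.8} implies $|q(k')||z'|\ge ch\beta_*$ for large $\La$. Now \eqref{3.6} follows from \eqref{3.2} and \eqref{3.7}.

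\smallskip
{\it Step~3.~Observing one function.} For complex $\varphi\in L^2$, let $\OO_t(\varphi)$ be the supremum of $|\lag b,\varphi\rag|$ over the outputs of programs of duration at most $t$. This is a continuous, translation-invariant seminorm. A Fourier component of $\varphi$ is an average of translates of $\varphi$ with unimodular weights, so
$$
\OO_t(\varphi)\ge\OO_t(\hat\varphi(k)e_k).
$$
By concatenation, $\OO_{t+2\delta}(\varphi)\ge\OO_t(U^*\varphi)$ for each propagator $U$ of Step~2. With $\zeta=0$, the outputs at time $\delta$ contain the ball of radius $c\delta$ in $\HH$. Hence $\OO_\delta(ze_k)\ge c\delta|z|$ for $|k|\le N_0$.

Applying Step~2 at most $\La$ times, we obtain $\OO_{3\La\delta}(ze_k)\ge\La^{-C\La}\sigma_k(z)$ for $|k|\le\La$. Thus there is a number $\gamma=\La^{-C\La}$ such that, for any $\varphi\in L^2$, some program of duration at most $3\La\delta$ has an output satisfying
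\begin{equation}\label{3.9}
|\lag b,\varphi\rag|\ge\gamma\sn\varphi .
\end{equation}

{\it Step~4.~Observing all functions.} We choose programs $\PP_1,\PP_2,\ldots$ of duration at most $3\La\delta$, with outputs $b_1,b_2,\ldots$. Each is run \emph{before} those already chosen. Let $U_j$ be the total propagator of $\PP_j,\ldots,\PP_1$, with $U_0=I$, and let $y_j=\Pi_\La U_{j-1}b_j$. As long as $j\le\La^{d+2}$, the total duration is at most $3\La^{-C_0-1}$. Thus \eqref{3.5} gives
$$
\sn{U_j^*\varphi}\ge\tfrac12\sn\varphi,\qquad|\lag y_j,\varphi\rag|\le2\sn\varphi,\qquad\varphi\in\HH_\La .
$$
We stop at step $j$ if
\begin{equation}\label{3.10}
\sum_{i\le j}\lag y_i,\varphi\rag^2\ge\frac{\gamma^2}8\sn\varphi^2\qquad\text{for all }\varphi\in\HH_\La .
\end{equation}
Otherwise, we take $\varphi$ violating \eqref{3.10} and choose $\PP_{j+1}$ by applying \eqref{3.9} to $U_j^*\varphi$. Consider the quadratic forms
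$$
Q_j=\frac{\gamma^2}8\sn\cdot^2+\sum_{i\le j}\lag y_i,\cdot\rag^2
$$
on $\HH_\La$. We have $\lag y_{j+1},\varphi\rag^2\ge\gamma^2\sn\varphi^2/4\ge Q_j(\varphi)$. The formula for the determinant of a rank-one perturbation gives $\det Q_{j+1}\ge2\det Q_j$. Hence
$$
2^j\le\frac{\det Q_j}{\det Q_0}\le(1+32j\gamma^{-2})^{\dim\HH_\La}\le\exp(C\La^{d+1}\log\La).
$$
For large $\La$, the process therefore stops at some $j<\La^{d+2}$.

By \eqref{3.10} and duality, any $y\in\HH_\La$ can be written as $\sum_i\alpha_iy_i$ with $|\alpha_i|\le\gamma^{-1}\La^C[y]$. We concatenate $\PP_j,\ldots,\PP_1$ and multiply the control of $\PP_i$ by $\alpha_i$. This gives the required loop and control.
\end{proof}

\begin{lemma}\label{L:3.2}
Let $\La$ be large and $\tau=\La^{-1/4}$. Suppose that $y\in\HH_\La$ and
$$
\e:=\tn{u_0}+[y]\le e^{-2\La^{3/2}}.
$$
Then there is an $\HH$-valued control with $\sup\|\eta\|\le C$ such that the solution of \eqref{0.1} exists on $J_{\theta+\tau}$, satisfies $\|u(t)\|_s\le C/\La$, and
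$$
\tn{u(\theta+\tau)-e^{\tau L}y}\le e^{-\La^{3/2}}\e .
$$
\end{lemma}

\begin{proof}
Suppose that $\dot v-Lv$ is a finite sum of terms $F_j(v_1,\ldots,v_j)$. By Lemma~\ref{L:2.1} and duality,
\begin{equation}\label{3.11}
\sigma_k^*(\hat v(t,k))\le C\lag k\rag^\kappa\Big(\sigma_k^*(\hat v(0,k))+\sup_{J_t}\sum\|v_1\|_s\cdots\|v_j\|_s\Big).
\end{equation}
For $|k|>N_0$, this remains true in the presence of an $\HH$-valued control.

Let $\zeta$ be the loop of Proposition~\ref{P:3.1}. By \eqref{3.11}, $[\Pi_\La U(\theta,0)u_0]\le\La^C\e$. So there is a control $\eta_1$ such that the solution of \eqref{3.4} with $w(0)=u_0$ satisfies
$$
\Pi_\La w(\theta)=y,\qquad\sup\|\eta_1\|+\sup\|w\|_s\le\e':=\La^{C\La}\e .
$$
We extend $\zeta$ and $\eta_1$ by zero to $[\theta,\theta+\tau]$. The difference $w(\theta+\tau)-e^{\tau L}y$ contains only frequencies $|k|>\La$. Applying \eqref{3.11} on $J_\theta$, and then \eqref{0.2} and \eqref{2.1} on $[\theta,\theta+\tau]$, we get
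$$
\tn{w(\theta+\tau)-e^{\tau L}y}\le C\e'\sup_{|k|>\La}\lag k\rag^{2\kappa}e^{-\nu|k|^2\tau}\le e^{-\nu\La^{7/4}/2}\e'.
$$

Let $\eta$ be the sum of $\eta_1$ and the control \eqref{3.1}. Then $u=\zeta+w+r$, where $r(0)=0$ and
$$
\dot r=Lr+A(\zeta)r+\big(F(\zeta+w+r)-F(\zeta)-A(\zeta)(w+r)\big).
$$
The expression in brackets is at least quadratic in $w+r$. The contraction argument of Proposition~\ref{P:1.1} shows that $r$ exists and $\sup\|r\|_s\le C\e'^2$. By \eqref{3.11}, also $[r(\theta+\tau)]\le C\e'^2$. For large $\La$,
$$
e^{-\nu\La^{7/4}/2}\e'+C\e'^2\le e^{-\La^{3/2}}\e .
$$
Since $\|\zeta\|\le\theta\le1/\La$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:2.3}]
(i) Let $\La_{j+1}=\lceil5\La_j/4\rceil$. We take $\La_0$ so large that Lemma~\ref{L:3.2} applies, $\sum_j2\La_j^{-1/4}<T/2$, and $3\La_j^{3/2}\ge2\La_{j+1}^{3/2}$ for all $j$.

On $J_{T/2}$ we use the zero control. By \eqref{0.3}, the numbers $e^{-\nu|k|^mT/2}/\sigma(k)$, $|k|>N_0$, are bounded. Hence $[e^{TL/2}u_0]\le C_T\|u_0\|_s$. Estimating the Duhamel term by \eqref{3.11}, we get $\tn{u(T/2)}\le C_T\|u_0\|_s$ for small $u_0$. This is at most $e^{-2\La_0^{3/2}}$ if $u_0$ is small enough.

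Now apply Lemma~\ref{L:3.2} with $y=0$ and $\La=\La_0,\La_1,\ldots$ in turn. The step with $\La_j$ ends at a state of norm at most $e^{-3\La_j^{3/2}}\le e^{-2\La_{j+1}^{3/2}}$, so the next step is possible. The resulting control is bounded, and $u(t)$ tends to zero in $H^s$ as $t$ tends to some time less than $T$. After that time, we extend $u$ and $\eta$ by zero.

(ii) The number $R$ does not depend on $s$, so Lemma~\ref{L:3.2} also holds with $s+1$ in place of $s$. Apply it with $u_0=0$ and $y=\e_\La w$, where $0<\e_\La<1/\La$ is small enough. The final state $v_\La$ satisfies
$$
\|\e_\La^{-1}v_\La-e^{\tau L}w\|_{s+1}\le e^{-\La^{3/2}}[w].
$$
It remains to let $\La\to\infty$.
\end{proof}

\section{Saturation and proof of Proposition~\ref{P:2.4}}\label{S:4}

\subsection{Large controls}

Let $V\subset\TT$ be a translation-invariant subspace containing the constants. Then $V=\{v\in\TT:\hat v(k)\in V_k\}$ for some subspaces $V_k\subset\C^n$. A \emph{$V$-control} is an $L^2$ function of time with values in the closure of $V$ in $H^{s-1}$.

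We write $u\go_Vv$ if, for any $\e>0$, some $V$-control steers $u$ to the $\e$-neighbourhood of $v$ in $H^s$ in a time less than $\e$. By Proposition~\ref{P:1.1}, this relation is transitive, and it is enough to use controls with finitely many Fourier modes. The relation is also closed with respect to $v$. Define
$$
\widehat V=\{\xi\in\TT:\ u\go_Vu+t\xi\ \text{ for all }u\in H^s,\ t\ge0\}.
$$
The next two lemmas are versions of the extension and scaling arguments of \cite{JK85,AS06,GHM18,Ner21}.

\begin{lemma}\label{L:4.1}
The set $\widehat V$ is a translation-invariant vector space containing $V$. If $u\go_{\widehat V}v$, then $u\go_Vv$.
\end{lemma}

\begin{proof}
Clearly $\widehat V$ is a translation-invariant convex cone. It contains $V$, as we see by using the control $\delta^{-1}t\xi$ on $J_\delta$ and letting $\delta\to0$. If the integer $a$ exceeds the degree of $\xi\in\widehat V$, then the sum of the translates of $\xi$ by the subgroup $(2\pi/a)\Z^d/2\pi\Z^d$ is constant. Hence $-\xi$ is a constant plus a sum of translates of $\xi$, and $-\xi\in\widehat V$.

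Let $\eta$ be a $\widehat V$-control with finitely many modes. As the mesh of a partition $\{t_i\}$ tends to zero,
$$
\sum_{t_i\le t}e^{(t-t_i)L}\int_{t_{i-1}}^{t_i}\eta\dd\tau\ \longrightarrow\ \int_0^te^{(t-\tau)L}\eta\dd\tau
$$
uniformly in $t$. By Proposition~\ref{P:1.1}\,(ii), the endpoint is thus approximated by free evolution interrupted by finitely many jumps in $\widehat V$. We replace the jumps, one after another, by short trajectories with $V$-controls. The error and the additional time can be made arbitrarily small.
\end{proof}

From now on, $W=\widehat V$, and $Q$ is the Fourier multiplier that acts at frequency $k$ as the orthogonal projection onto $W_k^\perp$.

\begin{lemma}\label{L:4.2}
Let $\xi_0\in\TT$, and let $\Gamma$ be a linear differential operator of order at most one whose coefficients are trigonometric polynomials. Assume that either $\Gamma=0$, or $\xi_0=0$ and $Q\Gamma^2=0$. Suppose that there are $\zeta_\lambda\in W$ and $\delta_\lambda\to0^+$ such that
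$$
\delta_\lambda Q\big(L\zeta_\lambda+F(v+\zeta_\lambda)\big)=Q\big(\xi_0+\Gamma v+E_\lambda(v)\big),
$$
where $E_\lambda$ is a polynomial in $(v,\nabla v)$ whose coefficients tend to zero in a fixed finite-dimensional space of trigonometric polynomials. Then
$$
u\go_Vu+t(\xi_0+\Gamma u)\qquad\text{for }u\in H^{s+1},\ t\ge0.
$$
If $\Gamma=0$, this holds for $u\in H^s$, so that $\xi_0\in W$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:1.1}\,(iii), a short free evolution reduces the proof to the case of analytic $u$. Let $\xi=\xi_0+\Gamma u$, and note that $Q\Gamma\xi=0$. Choose $\rho_0>0$ with $|u|_{2\rho_0}+|\xi|_{2\rho_0}<\infty$. Let $w=Qw$ solve
\begin{gather*}
\dot w=\delta_\lambda QLw+Q\Gamma w+r_\lambda,\qquad w(0)=0,\\
r_\lambda=\delta_\lambda QL(u+t\xi)+QE_\lambda(u+t\xi+w).
\end{gather*}
The operator $QL$ satisfies \eqref{0.2} on the range of $Q$, so this problem is locally well posed in the norms $|\cdot|_\rho$.

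Set $|w|_\rho^+=\sum_k\lag k\rag^2e^{\rho\lag k\rag}|\hat w(k)|$. If $\rho\le\rho_0$, $t\le1$, and $|w|_\rho\le1$, then
$$
|Q\Gamma w|_\rho\le C_1|w|_\rho^+,\qquad|r_\lambda|_\rho\le o(1)(1+|w|^+_\rho),
$$
where $C_1$ depends only on $\Gamma$ and $\rho_0$. Let $\rho(t)=\rho_0-(C_1+1)t$ for $t\le t_0:=\min\{1,\rho_0/(2C_1+2)\}$. The decrease of $\rho$ absorbs the terms containing $|w|^+_\rho$, and we obtain
$$
\frac{\dd}{\dd t}|w|_{\rho(t)}\le\delta_\lambda C_L|w|_{\rho(t)}+o(1)
$$
as long as $|w|_{\rho(t)}\le1$. Hence $w$ exists on $J_{t_0}$ for large $\lambda$ and tends to zero uniformly in $H^s$.

Define $\tilde u$ by $\tilde u(\delta_\lambda t)=\zeta_\lambda+u+t\xi+w(t)$. The equation for $w$ says that $Q(\p_t\tilde u-L\tilde u-F(\tilde u))=0$. So $\tilde u$ is a trajectory with a $W$-control. We precede it with a jump by $\zeta_\lambda$ and follow it with a jump by $-\zeta_\lambda$. By Lemma~\ref{L:4.1}, $u\go_Vu+t\xi$ for $t\le t_0$.

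We have used only the relations $Q(\xi_0+\Gamma u)=Q\xi$ and $Q\Gamma\xi=0$. They remain true when $u$ is replaced by $u+t\xi$, and $t_0$ does not change. Iteration gives the result for all $t$.
\end{proof}

\subsection{Polynomial spaces}

A \emph{column} is a vector $P(k)$ of $n$ polynomials in $\ii k$ with real coefficients. As a differential operator, it maps real scalar trigonometric polynomials $\varphi$ to $P\varphi\in\TT$. Finitely many columns $P_i$ generate a \emph{polynomial space}
$$
M=\Big\{\sum_iP_i\varphi_i\Big\},\qquad M_k=\mathop{\rm span}_i P_i(k).
$$
By Hilbert's basis theorem, submodules of $\R[\p_1,\ldots,\p_d]^n$ satisfy the ascending chain condition. Therefore every nonempty family of polynomial spaces has a maximal element. For a multilinear operator $G$ as in Section~\ref{S:2}, we denote by $\Ran G$ the polynomial space generated by the columns of $B_G$. It is the span of the values of $G$.

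\begin{definition}
Fix a polynomial space $M$. A column $P$ is \emph{inert} if $F_j(P\varphi,v^{j-1})\in M$ for all $j$, all $\varphi$, and all $v\in\TT$. It is \emph{passive} if $L^iP$ is inert for every $i\ge0$. If $P$ is not inert, let $(r,l)$ be the lexicographically largest pair of positive integers for which the operator
$$
G_P(v_1,\ldots,v_l,\varphi_1,\ldots,\varphi_r)=F_{r+l}(v_1,\ldots,v_l,P\varphi_1,\ldots,P\varphi_r)
$$
takes some value outside $M$. In particular, $\Ran G_P\not\subset M$.
\end{definition}

\begin{lemma}\label{L:4.4}
Let $V\supset M$, and let $P$ be a column.
\begin{enumerate}
\item[(a)] If $P$ is inert and $P\varphi\in W$, then $LP\varphi\in W$.
\item[(b)] If $P$ is not inert, then $G_P(\psi_1,\ldots,\psi_l,\varphi_1,\ldots,\varphi_r)\in W$ whenever all $\psi_i$ and $P\varphi_i$ belong to $W$.
\item[(c)] Suppose that $P$ is not inert, but the columns of $B_{G_P}$ are. Let $\psi$ and $\varphi$ have frequencies $|k|\le R$, where $\HH_{pR}\subset V$, and let $\Gamma v=G_P(v,\psi^{l-1},\varphi^r)$. Then $u\go_Vu+t\Gamma u$ for all $u\in H^{s+1}$ and $t\ge0$.
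\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta=P\varphi\in W$, and put $r=0$ if $P$ is inert. With $Z_1=L\zeta$ and $Z_i=F_i(\zeta^i)$ for $i\ge2$, we have
$$
\lambda L\zeta+F(v+\lambda\zeta)=F(v)+\sum_{i\ge1}\lambda^i\Big(Z_i+\sum_{j\ge1}\tbinom{i+j}iF_{i+j}(v^j,\zeta^i)\Big).
$$
For $i>r$, the inner sum lies in $M$ and is annihilated by $Q$. We claim that $QZ_i=0$ for $i>r$. Otherwise, take the largest $i$ with $QZ_i\ne0$. Lemma~\ref{L:4.2} with $\zeta_\lambda=\lambda\zeta$ and $\delta_\lambda=\lambda^{-i}$ gives $Z_i\in W$, a contradiction. For $r=0$, this proves (a).

Now let $r\ge1$ and $\psi\in W$. Take $\lambda=\mu^{p+1}$ and $\zeta_\lambda=\lambda\zeta+\mu\psi$. By the choice of $(r,l)$,
\begin{multline}\label{4.1}
\lambda^{-r}Q\big(L\zeta_\lambda+F(v+\zeta_\lambda)\big)\\
=Q\Big(Z_r+\sum_{j=1}^l\tbinom{r+j}rF_{r+j}\big((v+\mu\psi)^j,\zeta^r\big)+O(\mu^{-1})\Big),
\end{multline}
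where $O(\mu^{-1})$ refers to the coefficients of a polynomial in $(v,\nabla v)$. Divide by $\binom{r+l}r\mu^l$ and let $\mu\to\infty$. Lemma~\ref{L:4.2} gives $G_P(\psi^l,\varphi^r)\in W$, and (b) follows by polarisation.

In case (c), all terms of \eqref{4.1} that do not contain $v$ lie in $\HH_{pR}$, so $Q$ annihilates them. After division by $l\binom{r+l}r\mu^{l-1}$, the limit is $Q\Gamma v$. The values of $\Gamma$ lie in $\Ran G_P$, which is generated by inert columns. Hence $\Gamma^2$ takes values in $M$, and $Q\Gamma^2=0$. Lemma~\ref{L:4.2} applies again.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition~\ref{P:2.4}]
Call a polynomial space $M$ \emph{good} if there is $N$ such that, with $V=M+\HH_N$, we have $u_0\go_Vu_1$ for all $u_0,u_1\in H^s$. We must show that $\{0\}$ is good. Suppose not, and let $M$ be maximal among the polynomial spaces that are not good. Every strictly larger polynomial space is then good. We shall show that $M$ is good, which is a contradiction.

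Let $V=M+\HH_N$ and $W=\widehat V$, where $N\ge N_0$ will be enlarged finitely many times. There are three cases.

\smallskip
{\it Case~1.~Every column is passive.} Then all $F_j$ take values in $M$, so $M_k$ contains the range of $B(k)$. Repeated use of Lemma~\ref{L:4.4}\,(a) shows that $W_k$ contains the range of $K(k)$. This range is $\C^n$ for $|k|>N_0$. Hence $W=\TT$, and $M$ is good.

\smallskip
{\it Case~2.~Some column is not passive, and $B_{G_P}$ has a non-passive column for every non-inert $P$.} We build a sequence of non-passive columns $P_0,P_1,\ldots$. If $P_i$ is inert, we set $P_{i+1}=LP_i$. Otherwise, we take for $P_{i+1}$ a non-passive column of $B_{G_{P_i}}$. Since no $P_i$ is passive, infinitely many of them are not inert.

The spans of the tails $\{P_i\}_{i\ge a}$ over the field of rational functions decrease with $a$, so they stabilise. Hence there are indices $a<b$, with $P_a$ not inert, and polynomials $q\ne0$ and $q_i$ such that
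\begin{equation}\label{4.2}
qP_a=q_{a+1}P_{a+1}+\ldots+q_bP_b .
\end{equation}
For each non-inert $P_i$ with $a\le i<b$, apply Lemma~\ref{L:2.2} to $q$ and $G_{P_i}$, with $\varphi_1$ as the first argument. Let $N$ exceed the resulting numbers $R$. We claim that, for all $k\in\Z^d$,
\begin{equation}\label{4.3}
(\Ran G_{P_a})_k\subset W_k,\qquad P_i(k)\in W_k\quad\text{for }a<i\le b .
\end{equation}

This is trivial for $|k|\le N$. Let $|k|>N$, and assume \eqref{4.3} for all $|k'|\le|k|-1$. By \eqref{4.2}, we have $P_i(k')\in W_{k'}$ for $a\le i\le b$ whenever, in addition, $q(k')\ne0$. Consider $i=a,\ldots,b-1$ in turn. If $P_i$ is not inert, Lemmas~\ref{L:2.2} and~\ref{L:4.4}\,(b) give $(\Ran G_{P_i})_k\subset W_k$, and in particular $P_{i+1}(k)\in W_k$. If $P_i$ is inert, then $i>a$, so $P_i(k)\in W_k$ is already known. Lemma~\ref{L:4.4}\,(a) then gives $P_{i+1}(k)\in W_k$. This proves \eqref{4.3}.

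Thus $W$ contains $M+\Ran G_{P_a}$. This space is strictly larger than $M$, hence good. After enlarging $N$, Lemma~\ref{L:4.1} shows that $M$ is good.

\smallskip
{\it Case~3.~For some non-inert $P$, all columns of $B_{G_P}$ are passive.} Let
$$
S=\sum_{i<n}L^i\Ran G_P .
$$
This polynomial space is generated by inert columns, and it is $L$-invariant by the Cayley--Hamilton theorem. The space $M+S$ is strictly larger than $M$, hence good. We take $N$ large enough for $M+S$. We also require $N\ge pR$, where $R$ is given by Lemma~\ref{L:2.2} for $G_P$ and $q=1$.

For $y\in S$ and $v\in H^s$, the difference $F(v+y)-F(v)=\int_0^1A(v+\tau y)y\dd\tau$ lies in the closure of $M$ in $H^{s-1}$. This gives the following \emph{superposition principle}. Let $u$ be a trajectory with control $\eta$, and let $y$ solve $\dot y=Ly+\eta'$ in a finite-dimensional subspace of $S$. Then $u+y$ is a trajectory whose control differs from $\eta+\eta'$ by a $V$-control.

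We first prove that
\begin{equation}\label{4.4}
y_0\go_Vy_1\qquad\text{for all }y_0,y_1\in S .
\end{equation}
Let ${\cal C}=\{\xi\in S:0\go_V\xi\}$. Superposition with $y=e^{tL}y_0$ gives $y_0\go_Vy_0+\xi$ for $y_0\in S$ and $\xi\in{\cal C}$. So $\cal C$ is closed under addition, and it suffices to show that ${\cal C}=S$.

Let $\Gamma$ be as in Lemma~\ref{L:4.4}\,(c), and let $w\in\TT$. Take $v_j$ and $\e_j$ from Proposition~\ref{P:2.3}\,(ii). Then
$$
v_j\go_Vv_j+\e_j^{-1}\Gamma v_j,\qquad v_j+\e_j^{-1}\Gamma v_j\to\Gamma w\quad\text{in }H^s .
$$
Hence $\Gamma w\in{\cal C}$. Since $w$ is arbitrary, $\cal C$ contains the span of all such vectors. It also contains $S\cap\HH_N$. By Lemma~\ref{L:2.2} and polarisation, it therefore contains $\Ran G_P$.

Next, suppose that $\R\xi\subset{\cal C}$. We can go from $0$ to $\lambda\xi$, follow the linear evolution for a time $1/\lambda$ by superposition, and then add $-\lambda\xi$. The resulting point $\lambda(e^{L/\lambda}\xi-\xi)$ tends to $L\xi$ as $\lambda\to\infty$. Thus $\R L\xi\subset{\cal C}$. It follows that ${\cal C}=S$, which proves \eqref{4.4}.

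Finally, let $u_0,u_1\in H^s$ and $\e>0$. Since $M+S$ is good, Proposition~\ref{P:2.3}\,(i) shows that $u_0$ can be steered \emph{exactly} to zero in a time less than $\e$. The control has the form $\eta+\eta'$, where $\eta$ is a $V$-control and $\eta'$ takes values in a finite-dimensional subspace of $S$. Subtract from this trajectory the solution of
\begin{equation}\label{4.5}
\dot y=Ly+\eta'
\end{equation}
that vanishes at the initial time. By superposition, we get a trajectory with a $V$-control from $u_0$ to a point $y_0\in S$.

Similarly, a control of the same form steers $0$ to the $\e$-neighbourhood of $u_1$ in a time less than $\e$. Now subtract the solution of the corresponding equation \eqref{4.5} that vanishes at the \emph{final} time. It exists because only finitely many modes are involved. We get a trajectory with a $V$-control from a point $y_1\in S$ to the $\e$-neighbourhood of $u_1$.

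By \eqref{4.4} and Proposition~\ref{P:1.1}\,(ii), the two trajectories can be joined with arbitrarily small error and additional time. Hence $u_0\go_Vu_1$, and $M$ is good.
\end{proof}

\end{document}
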